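# From the Bose gas to quantum KdV

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the low-lying spectrum of a dense, weakly interacting Bose gas on a long ring. The potential is smooth, repulsive and of positive type, and no integrability is assumed. We show that the fine structure of Bogoliubov's levels is given by two quantum KdV Hamiltonians, one for each direction of propagation. At density $\rho$ this holds for lengths $L\le\rho^{1-\delta}$. That range contains the scale $L\sim\sqrt\rho$, beyond which the phonons are replaced by free fermions. This proves, on a ring, the universal crossover predicted by Pustilnik and Matveev. We also obtain the limits of the dynamics and of the matrix elements of the density.

## 1. Introduction and results

The one-dimensional Bose gas consists of $N$ identical particles on $\mathbb R/L\mathbb Z$ with a pair interaction. At high density $\rho=N/L$ and weak coupling its Hamiltonian, acting on symmetric functions, is
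$$H=-\sum_{j=1}^N\frac{\partial^2}{\partial x_j^2}+\frac1\rho\sum_{i<j}v_L(x_i-x_j).$$
Here $v_L$ is the periodisation of a fixed even Schwartz function $v\neq0$ with $v\ge0$ and $\hat v(k)=\int v(x)e^{-ikx}dx\ge0$. The total momentum is conserved. We write $E_0$ for the ground state energy.

In Bogoliubov's theory the excitations are independent phonons, with momenta in $\Gamma=\frac{2\pi}L\mathbb Z\setminus\{0\}$ and energies
$$e_k=\sqrt{k^4+2k^2\hat v(k)}=c|k|+\alpha|k|^3+O(|k|^5),\qquad c=\sqrt{2\hat v(0)},\quad \alpha=\frac{1+\hat v''(0)}{2c}.$$
For fixed $L$ and $N\to\infty$ this is a theorem [S, LNSS], and the corrections are known to all orders [BPS]. Dereziński and Napiórkowski [DN] let the volume grow, with an error which in dimension one is $O(N^{-1/2}L^5)$.

On a long ring $e_k$ is almost linear, so phonons travelling in the same direction are resonant. Pustilnik and Matveev [PM1, PM2] argued that wavelengths of order $\sqrt\rho$ are then governed by the quantum KdV Hamiltonian, and longer ones by the fermions of nonlinear Luttinger liquid theory [R, ISG]. They computed this crossover by Bethe ansatz in integrable models and predicted, from a formal gradient expansion, that it is universal; see also [RM]. To our knowledge it has not been proved for any non-integrable Bose gas.

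Let us recall the quantum KdV Hamiltonian [PM2, BR]. Let $\mathcal F$ be the algebraic bosonic Fock space with operators $a_n,a_n^*$, $n\in\mathbb Z\setminus\{0\}$. Put
$$C_\pm=\frac12\sum_{m,n\ge1}\sqrt{mn(m+n)}\,\big(a^*_{\pm m}a^*_{\pm n}a_{\pm(m+n)}+\text{h.c.}\big),\qquad Q^\tau_\pm=C_\pm+\tau\sum_{n\ge1}n^3a^*_{\pm n}a_{\pm n}.$$
Up to constants, the two terms of $Q_\pm^\tau$ are the normal ordered forms of $\int u^3$ and $\int u_x^2$. They preserve the finite-dimensional spaces
$$\mathcal F_{n,p}=\Big\{\textstyle\sum_m|m|a_m^*a_m=n,\quad\sum_m m\,a_m^*a_m=p\Big\}.$$
The operator $C_\pm$ is the cut-and-join operator. Its eigenvectors are the Schur functions, indexed by partitions $\lambda$, and its eigenvalues are the free fermion energies [D]
$$\mathfrak c(\lambda)=\tfrac12\sum_i\big[(\lambda_i-i+\tfrac12)^2-(-i+\tfrac12)^2\big].$$

Define
$$c_1=-\frac1{4\pi c}\int_{\mathbb R}\frac{q^4\hat v(q)^2}{e_q^3}\,dq,\qquad g=\frac32\sqrt{\frac c{2\pi\rho}}\Big(\frac{2\pi}L\Big)^2,$$
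$$H_{\rm eff}=\sum_{n\ne0}\Big(e_{2\pi n/L}+\frac{c_1}\rho\frac{2\pi|n|}L\Big)a_n^*a_n+g\,(C_++C_-).$$
We fix $\delta\in(0,1)$ and consider any sequence $(N,L)$ with
$$L\to\infty,\qquad L\le\rho^{1-\delta}.\tag{1}$$
Let $\mathcal H_{n,p}$ be spanned by the eigenfunctions of $H-E_0$ with momentum $2\pi p/L$ and eigenvalue in $\frac{2\pi c}L(n-\frac12,n+\frac12]$. Our main result is the following.

**Theorem 1.1.** *Fix integers $n\ge0$ and $p$. In the limit (1), eventually $\dim\mathcal H_{n,p}=\dim\mathcal F_{n,p}$. The ordered eigenvalues of $H-E_0$ on $\mathcal H_{n,p}$ differ from those of $H_{\rm eff}$ on $\mathcal F_{n,p}$ by $o(g)=o(\rho^{-1/2}L^{-2})$.*

For example, the two lowest levels of momentum $4\pi/L$ are separated by
$$\sqrt{(e_{4\pi/L}-2e_{2\pi/L})^2+4g^2}+o(g).$$
Bogoliubov's theory omits $4g^2$, which is the dominant term when $L\gg\sqrt\rho$.

**Corollary 1.2.** *Suppose also that $\sqrt\rho/L$ has a finite limit, and put $\tau=\lim\alpha(2\pi/L)^3/g$. As $E$ runs over the eigenvalues of $H$ on $\mathcal H_{n,p}$, the numbers*
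$$g^{-1}\Big(E-E_0-\frac{2\pi n}L\big(c+\frac{c_1}\rho\big)\Big)$$
*converge, with multiplicity, to the eigenvalues of $Q_+^\tau+Q_-^\tau$ on $\mathcal F_{n,p}$. If $L/\sqrt\rho\to\infty$, the limits are $\mathfrak c(\lambda_+)+\mathfrak c(\lambda_-)$, where $\lambda_\pm$ runs over the partitions of $(n\pm p)/2$.*

The inverse mass of these fermions, $\frac32\sqrt{c/2\pi\rho}$, is the one predicted in [PM2]. Our second result concerns the states.

**Theorem 1.3.** *In the limit (1) there are unitary maps $U:\mathcal F_{n,p}\to\mathcal H_{n,p}$ such that, for every $T$,*
$$\sup_{|t|\le T/g}\big\|e^{-it(H-E_0)}U-Ue^{-itH_{\rm eff}}\big\|\to0 .$$
*Moreover, for fixed $m\ne0$, $F\in\mathcal F_{n,p}$ and $F'\in\mathcal F_{n',p'}$,*
$$\sqrt{\frac c{2\pi\rho|m|}}\;\Big\langle UF,\sum_je^{2\pi imx_j/L}\,UF'\Big\rangle\to\big\langle F,(a_m^*+a_{-m})F'\big\rangle .$$

These results concern fixed levels of a ring. They do not cover the thermodynamic limit at fixed $\rho$, in which [PM2] is phrased, nor the contact interaction.

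## 2. Proofs

We construct an approximate ground state to arbitrary order. This is a Jastrow–Feenberg expansion [F] in the collective variables of Bogoliubov and Zubarev [BZ]. We then build quasimodes and show by counting that no eigenvalue is missed, a scheme used in [BKP] for the Lax matrix of the Toda chain. The counting combines Bochner's formula, as in Helffer and Sjöstrand [HS], with Bose symmetry.

Implicit constants do not depend on $N$, $L$ or the momenta. Bounds containing an exponent $R$ hold for every large $R$, and *negligible* means $O(\rho^{-R})$ for every $R$. Momenta are summed over $\Gamma$ unless we say otherwise. We write $|\mathbf k|=\sum|k_i|$ and $\langle\mathbf k\rangle=(1+|\mathbf k|^2)^{1/2}$. We put $\kappa=\rho^{-\delta/4}$, so that $L/\sqrt N\le\kappa$, and note that $N\le\rho^2$. We fix $k_0>0$ with $\hat v\ge\hat v(0)/2$ on $[-k_0,k_0]$.

### 2.1 Jastrow and Riccati

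Let $\nu_k=N^{-1}\sum_je^{ikx_j}$, so $\nu_0=1$. Write $\nu_{\mathbf k}=\prod\nu_{k_i}$, $\partial_k=\partial/\partial\nu_k$ and $\nabla_j=\partial/\partial x_j$. After dropping a constant, $H=-\Delta+V$ with $V=\frac N2\sum\hat v(k)|\nu_k|^2$. For polynomials in the $\nu_k$, the chain rule gives
$$\nabla F\cdot\nabla F'=-\frac1N\sum_{k,l}kl\,\nu_{k+l}\,\partial_kF\,\partial_lF',\qquad-\Delta F=\sum_kk^2\nu_k\partial_kF+\frac1N\sum_{k,l}kl\,\nu_{k+l}\,\partial_k\partial_lF.\tag{2}$$
Put $w_k=(e_k-k^2)/(2k^2)$ and $\omega_k=kw_k$, so that $\omega_k(k+\omega_k)=\hat v(k)/2$. Let $s=s^0+t$ with $s^0=\frac12\sum w_k\nu_k\nu_{-k}$. Then (2) gives
$$e^{Ns}He^{-Ns}=\sum_kk^2w_k+N\Big(\mathcal R-\sum_ke_k\nu_k\partial_kt\Big),$$
$$\mathcal R=-\sum_kk^2\,\partial_kt\,\partial_{-k}t+\sum_{k+l\ne0}kl\,\nu_{k+l}\,\partial_ks\,\partial_ls-\frac1{\rho L}\sum_{k,l}kl\,\nu_{k+l}\,\partial_k\partial_lt.\tag{3}$$

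A function $a$ on a subset of $\Gamma^m$ is a *symbol* if $|a(\mathbf k)|\lesssim\langle\mathbf k\rangle^{-R}$ and
$$|a(\mathbf k)-a(\mathbf k')|\lesssim\langle\mathbf k\rangle^{-R}d(\mathbf k,\mathbf k')\quad\text{whenever}\quad d(\mathbf k,\mathbf k'):=\sum_i\frac{|k_i-k_i'|}{|k_i|}\le\frac12 .$$
A real, even, symmetric function $s_m$ on $\Gamma_m=\{\mathbf k\in\Gamma^m:\sum k_i=0\}$ is *admissible* if $|\mathbf k|s_m(\mathbf k)$ is a symbol.

The kernel $w$ is admissible, since $|k|w_k=\hat v/(|k|+\sqrt{k^2+2\hat v})$. We also have $e_k\asymp|k|\langle k\rangle$ and $|de_k/dk|\lesssim\langle k\rangle$. Hence the quotient of a real, even, symmetric symbol by $\mathcal E(\mathbf k)=\sum e_{k_i}$ is admissible.

**Lemma 2.1.** *Let $s_m$ be admissible. Put $u_m(\mathbf l)=k\,s_m(k,\mathbf l)$ with $k=-\sum l_i$, and $u_m(\mathbf l)=0$ if $k=0$. Then $u_m$ is a symbol on all of $\Gamma^{m-1}$.*

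*Proof.* The size bound holds because $|k|\le|\mathbf l|$. For the difference bound we may assume $d=d(\mathbf l,\mathbf l')\le1/4$. Note that $|k-k'|\le|\mathbf l|d$. If $|k-k'|<|k|/4$, admissibility gives
$$|u_m(\mathbf l)-u_m(\mathbf l')|\lesssim\langle\mathbf l\rangle^{-R}|\mathbf l|^{-1}\big(|k-k'|+|k|d\big)\lesssim\langle\mathbf l\rangle^{-R}d.$$
Otherwise $|k|+|k'|\lesssim|\mathbf l|d$, and each of the two values obeys this bound. ∎

**Proposition 2.2.** *Fix an integer $A\ge48/\delta$. There are admissible kernels $s_{m,h}$, for $m\ge2$, $h\ge0$, $m+2h\le A$, with $s_{2,0}=w$ and the following property. If*
$$s_m=\sum_h\rho^{-h}s_{m,h},\qquad s=\sum_m\frac1{m!}\sum_{\Gamma_m}s_m(\mathbf k)\nu_{\mathbf k},$$
*then $e^{Ns}He^{-Ns}$ is the sum of a constant $E_*=O(L)$ and finitely many terms $N\rho^{-h}\sum_{\Gamma_m}a(\mathbf k)\nu_{\mathbf k}$, where $a$ is a symbol and $m+2h>A$.*

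*Proof.* Admissible kernels produce symbols in (3). Indeed, the kernels of the first two sums are multiples of products $u_m(\mathbf l)u_{m'}(\mathbf l')$, and those of the third are multiples of $\rho^{-1}L^{-1}\sum_qq\,u_m(q,\mathbf l)$. The momentum of the extra factor $\nu_{k+l}$, when present, is minus the sum of the others. So Lemma 2.1 applies.

Give a term $\rho^{-h}\nu_{k_1}\cdots\nu_{k_m}$ the weight $m+2h$. The part $(m,h)$ of $\mathcal R$ involves only kernels of smaller weight, together with $s_{m+2,h-1}$. By induction on the weight and then on $h$, we may therefore define $\mathcal E\,s_{m,h}/m!$ to be the symmetrised kernel of that part. Momentum conservation excludes terms of degree one. The terms of degree zero add up to $E_*=\sum k^2s_2(k,-k)=O(L)$. ∎

### 2.2 The drift

By (2), $-\Delta\nu_k+2N\nabla s\cdot\nabla\nu_k=\varepsilon_k\nu_k+\beta_k$, where
$$\varepsilon_k=k^2+2k^2s_2(k,-k)=e_k\big(1+O(\rho^{-1})\big),\qquad\beta_k=\sum_{m\ge2}\frac1{m!}\sum_{l_1+\dots+l_m=k}b_m(\mathbf l)\nu_{\mathbf l},$$
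$$b_m(\mathbf l)=2k^2s_{m+1}(-k,\mathbf l)-2k\sum_{i=1}^mu_m(l_1,\dots,\widehat{l_i},\dots,l_m).$$

**Lemma 2.3.** *We have $|b_m(\mathbf l)|\lesssim k^2|\mathbf l|^{-1}\langle\mathbf l\rangle^{-R}$. For momenta of size $O(1/L)$,*
$$\varepsilon_k=e_k+\frac{c_1|k|}\rho+o(g),\qquad\frac{b_2(l,l')}{2c|l+l'|}=\vartheta(l,l')+o(1).$$
*Here $\vartheta(l,l')=\frac34$ if $ll'>0$, and $\vartheta(l,l')=-\dfrac{|l+l'|}{4\max(|l|,|l'|)}$ if $ll'<0$.*

*Proof.* The first term of $b_m$ has the stated bound. Let $l_m$ be an entry of largest modulus. If $|k|\ge|l_m|/2$, the second term has that bound too. Otherwise replace $l_m$ by $l_m-k$, which gives $\mathbf l^*\in\Gamma_m$ with $d(\mathbf l,\mathbf l^*)=|k|/|l_m|$. At $\mathbf l^*$ the sum over $i$ equals $(\sum l_i^*)s_m(\mathbf l^*)=0$. Lemma 2.1 then gives the bound.

The first steps of the recursion read
$$\mathcal E\,s_{3,0}=2\sum_{i<j}\omega_{k_i}\omega_{k_j},\qquad\mathcal E\,s_{4,0}=2(y_{12}y_{34}+y_{13}y_{24}+y_{14}y_{23})+2\sum_{i<j}\sum_{n\ne i,j}y_{ij}\,\omega_{k_n},$$
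$$e_k\,s_{2,1}(k,-k)=\frac1L\sum_q\Big[q(q-k)s_{3,0}(q,k-q,-k)+\frac{q^2}2s_{4,0}(q,-q,k,-k)\Big].\tag{4}$$
Here $y_{ij}=(k_i+k_j)s_{3,0}(k_i,k_j,-k_i-k_j)$, and terms with a vanishing argument are omitted.

At momenta $O(1/L)$ we have $\omega_k=\frac c2\operatorname{sgn}k+o(1)$, hence $s_3=-(c+o(1))/(4\max|k_i|)$. With $k=l+l'$,
$$b_2(l,l')=2k^2s_3(-k,l,l')+2k(\omega_l+\omega_{l'})+o(1/L),$$
which gives the value of $\vartheta$.

Now let $k=O(1/L)$ and $|q|\ge2|k|$, and put $r=-q\omega_q^2/e_q$. At the point $(q,-q,k,-k)$ we have $y_{12}=y_{34}=0$. Up to errors $O(|k/q|\langle q\rangle^{-R})$, we also have $y_{13}=y_{14}=r$ and $y_{23}=y_{24}=-r$, so $2e_qs_{4,0}=-4r^2-8r\omega_q$. Up to $O(|k|\langle q\rangle^{-R})$, the bracket in (4) therefore equals
$$qr-\frac{q^2(r^2+2r\omega_q)}{e_q}=-\frac{q^2\omega_q^2(e_q-q\omega_q)^2}{e_q^3}=-\frac{q^4\hat v(q)^2}{4e_q^3}.$$
For $|q|<2|k|$, the bracket and this last function are both $O(1/L)$. Comparing the Riemann sum with its integral gives $e_ks_{2,1}=cc_1/2+O(1/L)$. Thus
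$$\varepsilon_k=e_k+c_1|k|/\rho+O(\rho^{-1}L^{-2}+\rho^{-2}L^{-1}),$$
and the error is $o(g)$. ∎

### 2.3 Localisation

Put $Y=N\sum\langle k\rangle^{-4}|\nu_k|^2$, $Y_0=\kappa^2\rho$ and $G=\{Y\le Y_0\}$. On $\{Y\le3Y_0\}$,
$$\|\langle k\rangle^{-2}\nu\|_{\ell^2(\Gamma)}\lesssim\kappa L^{-1/2},\qquad\|\langle k\rangle^{-3}\nu\|_{\ell^1(\Gamma)}\lesssim\kappa.\tag{5}$$
By Lemma 2.1 and Young's inequality, on the same set
$$\|\langle k\rangle^Rk\,\partial_ks\|_{\ell^2}\lesssim\kappa L^{-1/2},\qquad\|\langle k\rangle^Rk\,\partial_ks\|_{\ell^1}\lesssim\kappa.\tag{6}$$

Let $\chi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Define
$$S=N\big(s^0+\chi(Y/Y_0)\,t\big),\qquad W=e^SHe^{-S}-E_*,\qquad\mathcal L=-\Delta+2\nabla S\cdot\nabla .$$
The $C^2$ norm of $S$ and the supremum of $|W|$ are bounded by a power of $\rho$. On $G$, Proposition 2.2 and (5) give $|W|\lesssim N\kappa^A\le\rho^{-10}$.

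Let $\mu$ be the probability measure proportional to $e^{-2S}dx$, with expectation $\mathbb E$. Then $H-E_*$ is unitarily equivalent to $\mathcal L+W$ on $L^2(\mu)$, and the equivalence preserves momentum.

Suppose $V\lesssim\rho$, which holds in particular when $Y\lesssim\rho$. Majorise the indicator of a unit interval by a nonnegative Schwartz function with spectrum in $[-k_0,k_0]$. By Cauchy–Schwarz, each unit interval contains at most $C\rho(1+\sqrt{V/\rho})\lesssim\rho$ particles. Sobolev's inequality on unit intervals and duality then give
$$\sum_j|\phi(x_j)|^2\lesssim N\sum_{\Gamma\cup\{0\}}\langle k\rangle^2|\phi_k|^2,\qquad\sum_{\Gamma\cup\{0\}}\langle k\rangle^{-2}|\hat r_k|^2\lesssim|r|^2.\tag{7}$$
Here $\phi=\sum\phi_ke^{ikx}$, and for any $r\in\mathbb C^N$ we set
$$\hat r_k=N^{-1/2}\sum_je^{ikx_j}r_j .$$

**Lemma 2.4.** *The measure $\mu(G^c)$ is negligible. If $f$ is a normalised eigenfunction of $\mathcal L+W$ with eigenvalue at most $1$, then $\mathbb E\big[1_{G^c}(|f|^2+|\nabla f|^2+|\nabla^2f|^2)\big]$ is negligible.*

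*Proof.* Use $|\mathbf k|^{-1}\le|k_1k_2|^{-1/2}$, Young's inequality and (5). On $\{Y\le3Y_0\}$ they give
$$N|t|\lesssim\kappa N\sum|k|^{-1}\langle k\rangle^{-4}|\nu_k|^2\lesssim\kappa(Ns^0+Y).$$
Hence $-C\kappa Y_0\le S\le2Ns^0+C\kappa Y_0$ everywhere. Under the uniform measure, $Ns^0$ has mean $\frac12\sum w_k\lesssim L\log L\lesssim\kappa Y_0$. By Jensen's inequality, the density of $\mu$ with respect to that measure is at most $e^{C\kappa Y_0}$.

We use Talagrand's inequality [T, M] in the following form. Let $\xi_j$ be independent centred vectors in a separable Hilbert space, with $\|\xi_j\|\le b$ and $\sum_j\mathrm E|\langle u,\xi_j\rangle|^2\le1$ for all unit $u$. Then $\|\sum\xi_j\|$ exceeds $C(\mathrm E\|\sum\xi_j\|+\sqrt x+bx)$ with probability at most $e^{-x}$, where $C$ is universal.

Take $\xi_j=N^{-1/2}(\langle k\rangle^{-2}e^{ikx_j})_{k\in\Gamma}$. Then $\|\sum\xi_j\|=\sqrt Y$ has mean $O(\sqrt L)$, and $b\lesssim\rho^{-1/2}$. So the uniform measure of $G^c$ is at most $e^{-c'Y_0}$ for some $c'>0$. This proves the first assertion.

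For the second we use Agmon's method. Let $\Phi=\frac N2\sum_{|k|>k_0}k^{-2}\langle k\rangle^{-4}|\nu_k|^2$. By (2), $-\Delta\Phi\ge Y-CV-CL$. Where $V\lesssim\rho$, (7) gives
$$|\nabla\Phi|^2+|\nabla V|^2+|\nabla Y|^2\lesssim Y\lesssim N.$$
Every real vector field $\Xi$ satisfies $-\Delta\ge\operatorname{div}\Xi-|\Xi|^2$. Take $\Xi=-a\chi(V/\rho)\nabla\Phi$ with $a>0$ small. The derivative of the cutoff contributes $O(N/\rho)=O(L)$, so
$$H\ge\tfrac a2\chi(V/\rho)Y+\tfrac12V-CL\ge c'\min(Y,\rho)-CL.$$

Let $H\Psi=E\Psi$ with $\|\Psi\|=1$ and $E\le E_*+1=O(L)$. Put $\varphi=b\min(Y,\rho)$ with $b>0$ small. Then $|\nabla\varphi|^2\le\frac{c'}2\min(Y,\rho)$, and
$$\langle e^\varphi\Psi,(H-E)e^\varphi\Psi\rangle=\int|\nabla\varphi|^2e^{2\varphi}|\Psi|^2.$$
Therefore $\int(\frac{c'}2\min(Y,\rho)-CL)e^{2\varphi}|\Psi|^2\le0$, which implies $\|e^\varphi\Psi\|\le e^{CL}$. The same identity then gives $\|e^\varphi\nabla\Psi\|\le\rho\,e^{CL}$.

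Since $L\le\kappa^2Y_0$, both $\Psi$ and $\nabla\Psi$ are negligible in $L^2(\{Y\ge2Y_0/3\})$. The function $\Psi'=(1-\chi(3Y/Y_0))\Psi$ equals $\Psi$ on $G^c$. By the eigenvalue equation, $\|\nabla^2\Psi'\|=\|\Delta\Psi'\|$ is negligible too. Passing from $\Psi$ to $f$ costs only a power of $\rho$. ∎

Lemma 2.4 and $\mathcal L\ge0$ give $E_0-E_*\ge-C\rho^{-10}$, and the test function $1$ gives $E_0-E_*\le C\rho^{-10}$. We absorb this difference into $W$, so that **from now on $\mathcal L+W$ represents $H-E_0$**. Norms are those of $L^2(\mu)$.

A *low state of level $\Lambda$* is a unit vector $f$ in the span of boundedly many eigenfunctions, with momentum $2\pi p/L$ and eigenvalues at most $\Lambda/L$. Here $p$ and $\Lambda$ are fixed. The conclusion of Lemma 2.4 holds for such $f$. With $X=\nabla f$ we have
$$\|Wf\|\lesssim\rho^{-10},\qquad\|X\|^2\lesssim L^{-1},\qquad\|\mathcal Lf\|^2\le\frac\Lambda L\|X\|^2+o(L^{-2}).\tag{8}$$

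### 2.4 Bochner and Bose symmetry

**Proposition 2.5.** *Let $f$ be a low state of level $\Lambda$, and fix $K\ge1$. With $C$ independent of $K$,*
$$\sum_k|k|\langle k\rangle^{-5}\|\hat X_k\|^2\le CL^{-2},\tag{9}$$
$$\|X\|^2\le\sum_{0<|k|\le K/L}\|\hat X_k\|^2+\frac C{KL}+o(L^{-1}),\tag{10}$$
$$\|\nabla X\|^2\le\frac{\Lambda-2\pi c}L\|X\|^2+o(L^{-2}).\tag{11}$$

*Proof.* Let $\theta\ge0$ be smooth, even, supported in $[-1,1]$ and of integral $1$, regarded as a function on the circle. Put $\kappa_1=\kappa\sqrt{\log L}=o(1)$ and
$$\mathcal D=\frac1\rho\sum_{i,j}\theta(x_i-x_j)|X_i-X_j|^2,\qquad\mathcal Q=\sum_kk^2w_k|\hat X_k|^2,\qquad\mathcal A=\sum_{\Gamma\cup\{0\}}\frac{|k|+L^{-1}}{\langle k\rangle^5}|\hat X_k|^2.$$
These quantities are at most $\rho^C|X|^2$, so $G^c$ contributes negligibly to their expectations.

*Step 1: nearby particles have nearly equal gradients.* Fix $i\ne j$. Let $x_i-x_j$ run over $[-1,1]$, keeping the midpoint and the other particles fixed. By Bose symmetry, $X_i-X_j$ vanishes at the centre of this segment. So its $L^2$ norm on the segment is bounded by that of $(\nabla_i-\nabla_j)^2f$.

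Moving two particles changes $\sqrt Y$ by $O(\rho^{-1/2})$. A segment which meets $G$ therefore lies in $\{Y\le2Y_0\}$. There $|\nabla_iS|+|\nabla_jS|\lesssim\kappa$ by (6), so the density of $\mu$ varies along the segment by a bounded factor. Each particle also has only $O(\rho)$ neighbours within distance $1$. Summing over $i,j$ gives
$$\mathbb E[1_G\mathcal D]\lesssim\|\nabla X\|^2.\tag{12}$$

*Step 2: on $G$, the vector $X$ is close to a smooth field.* For $k\in\Gamma\cup\{0\}$ let $\xi_k=\hat\theta(k)\hat X_k$. Put
$$\zeta(x)=\frac1\rho\sum_j\theta(x-x_j)X_j=N^{-1/2}\sum_{\Gamma\cup\{0\}}\xi_ke^{-ikx},\qquad\Theta(x)=\frac1\rho\sum_j\theta(x-x_j)=1+O(\kappa).$$
By Cauchy–Schwarz, $\|\langle k\rangle^R\xi\|_{\ell^1}^2\lesssim\mathcal A\,L\log L$. The remainders $r_j=X_j-\zeta(x_j)$ satisfy
$$\Theta(x_j)r_j=\frac1\rho\sum_i\theta(x_j-x_i)(X_j-X_i)+(1-\Theta(x_j))\zeta(x_j).$$
So (5) and (7) give $|r|^2\lesssim\mathcal D+\kappa_1^2\mathcal A$. Next,
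$$(1-\hat\theta(k))\hat X_k=\sum_{l\in\Gamma\cup\{0\},\ l\ne k}\nu_{k-l}\,\xi_l+\hat r_k.$$
By (5) and (7), the right side has squared norm $O(\mathcal D+\kappa_1^2\mathcal A)$ in $\ell^2$ with weight $\langle k\rangle^{-4}$. Now $1-\hat\theta(k)\gtrsim1$ for $|k|>k_0$, while $k^2w_k\gtrsim|k|$ for $|k|\le k_0$. Hence
$$\mathcal A\lesssim\mathcal Q+\mathcal D+L^{-1}|\hat X_0|^2\quad\text{on }G.\tag{13}$$

*Step 3: the Hessian of $S$.* Let $\phi=\sum\phi_ke^{ikx}$ with $\phi_k=-k^2\partial_ks$. On $G$,
$$\bar X\cdot S''X=\mathcal Q-\sum_{k,l}kl\,(\partial_k\partial_lt)\,\overline{\hat X_{-k}}\hat X_l+\sum_j\phi(x_j)|X_j|^2.$$
The middle term is $O(\kappa\mathcal A)$, by admissibility, (5) and the bound $|kl|/(|k|+|l|)\le|kl|^{1/2}$.

In the last term, (6) and (7) allow us to replace $X_j$ by $\zeta(x_j)$ at a cost $O(\kappa_1|r|\mathcal A^{1/2}+\kappa|r|^2)$. What remains is
$$\sum_{k\in\Gamma}\ \sum_{l,l'\in\Gamma\cup\{0\}}\phi_k\,\xi_l\,\bar\xi_{l'}\,\nu_{k-l+l'}.$$
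The terms with $k\ne l-l'$ contribute $O(\kappa_1^2\mathcal A)$, by the $\ell^2$ bounds in (5) and (6). For $k=l-l'$ use $|k|\le|l|+|l'|$. Those terms are bounded by
$$2\|\phi_k/k\|_{\ell^2}\|l\xi_l\|_{\ell^2}\|\xi\|_{\ell^1}\lesssim\kappa_1\mathcal A.$$
Altogether $\bar X\cdot S''X=\mathcal Q+O(\kappa_1(\mathcal A+\mathcal D))$ on $G$.

*Step 4: conclusion.* Bochner's formula reads
$$\|\mathcal Lf\|^2=\|\nabla X\|^2+2\,\mathbb E[\bar X\cdot S''X].$$
Also $\|\hat X_0\|^2=(2\pi p/L)^2/N$. Combining Step 3 with (8), (12) and (13), we obtain
$$\|\nabla X\|^2+2\,\mathbb E\mathcal Q\le\frac\Lambda L\|X\|^2+o(L^{-2}),\qquad\mathbb E\mathcal A+\mathbb E\mathcal D\lesssim L^{-2}.\tag{14}$$
This contains (9). Expanding the square in $\mathcal D$ gives
$$\sum_j\Theta(x_j)|X_j|^2=\tfrac12\mathcal D+\sum_{\Gamma\cup\{0\}}\hat\theta(k)|\hat X_k|^2.$$
Here $|\hat\theta|\le1$, and the terms with $|k|>K/L$ sum to $O(L\mathcal A/K)$. This proves (10).

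Finally, $2k^2w_k\ge(2\pi c-o(1))/L$ for $0<|k|\le K/L$. Insert this and (10) in (14). Since $K$ is arbitrary, (11) follows. ∎

### 2.5 Moments

Put $\sigma_k=|k|/\sqrt{N\varepsilon_k}\asymp N^{-1/2}\min(1,|k|^{1/2})$ and $z_k=\nu_k/\sigma_k$. Write
$$\gamma_k=\frac{\beta_k}{\varepsilon_k\sigma_k}=\sum_{m\ge2}\ \sum_{q_1+\dots+q_m=k}B_m(\mathbf q)z_{\mathbf q}.$$
For $m\ge2$ we have $\prod\sigma_{q_i}\lesssim N^{-m/2}|\mathbf q|$. So Lemma 2.3 gives
$$|B_m(\mathbf q)|\lesssim|k|^{1/2}N^{-(m-1)/2}\langle\mathbf q\rangle^{-R}.\tag{15}$$
It also gives $|b_m(\mathbf q)|\sigma_{q_1}/(\varepsilon_k\sigma_k)\lesssim\langle\mathbf q\rangle^{-R}$. Applying (5) to the other factors, we get
$$|\gamma_k|^2\lesssim\frac{\kappa^2}L\sum_l\langle l\rangle^{-2}|z_l|^2\quad\text{on }G.\tag{16}$$
By (2),
$$\nabla z_k\cdot\nabla z_{-k}=\varepsilon_k,\qquad\nabla z_k\cdot\nabla z_l=-\operatorname{sgn}(kl)\sqrt{\varepsilon_k\varepsilon_l}\;\sigma_{k+l}z_{k+l}\quad(k+l\ne0).\tag{17}$$
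On $G$ we have $\mathcal Lz_k=\varepsilon_k(z_k+\gamma_k)$. Integration by parts gives, uniformly in $k$,
$$\mathbb E[\Phi z_k]=\varepsilon_k^{-1}\mathbb E[\nabla\Phi\cdot\nabla z_k]-\mathbb E[\Phi\gamma_k]+O\big(\rho^C\,\mathbb E[1_{G^c}|\Phi|]\big).\tag{18}$$
The last term is negligible in every application below.

**Lemma 2.6.** *For each $n$, $\sup_k\|z_k\|_{L^{2n}(\mu)}\lesssim1$. For a low state $f$, $\sup_k\|z_kf\|\lesssim1$.*

*Proof.* Both suprema are finite; call them $M$ and $M'$. Take $\Phi=z_k^{n-1}z_{-k}^n$ in (18), and use (16) and $|\nabla z_k|^2=\varepsilon_k$. This gives
$$M^{2n}\le(2n-1)M^{2n-2}+C\kappa M^{2n}+o(1).$$
Likewise, $\Phi=|f|^2z_{-k}$ and (8) give $M'^2\le1+CM'+C\kappa M'^2+o(1)$. ∎

The next lemma says that a low state hardly overlaps a monomial containing an unpaired mode of momentum $\gg1/L$. For a low state $f$, put
$$\eta_k=\varepsilon_k^{-1/2}\|\hat X_{-k}\|+(N|k|)^{-1/2}.$$
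By (9) and Cauchy–Schwarz, uniformly in $K\ge1$,
$$\sum_{|k|>K/L}\langle k\rangle^{-3}\eta_k\lesssim K^{-1/2}+\kappa.\tag{19}$$

**Lemma 2.7.** *With $r=N^{-1/2}$, and with constants depending on the degrees,*
$$|\mathbb E[\bar fz_kz_{\mathbf l}]|\lesssim\langle\mathbf l\rangle\big(\eta_k+1_{\{-k\text{ is an entry of }\mathbf l\}}+r\big),\tag{20}$$
$$\sum_{q_1+\dots+q_m=k}\langle\mathbf q\rangle^{-R}\,|\mathbb E[\bar fz_{\mathbf q}z_{\mathbf l}]|\lesssim\langle\mathbf l\rangle L^{m-2}(1+Lr)\qquad(m\ge2,\ k\in\Gamma).\tag{21}$$

*Proof.* By Lemma 2.6, (20) holds with $r=1$. Suppose it holds in all degrees for some $r$.

Apply it in (21) with $q_1$ as the distinguished momentum. The sum has $m-1$ free momenta. By (19), the factor $\eta_{q_1}$ makes one of the summations cost $O(1)$ instead of $O(L)$. The indicator removes one free momentum; for $m=2$, note that $q_1+q_2=0$ cannot occur. So (21) holds with the same $r$.

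Now take $\Phi=\bar fz_{\mathbf l}$ in (18). We have $\varepsilon_k^{-1}|\nabla\bar f\cdot\nabla z_k|=\varepsilon_k^{-1/2}|\hat X_{-k}|$. Together with (17) and Lemma 2.6, this bounds the gradient term by the first two terms of (20). By (15) and (21), the term containing $\gamma_k$ is at most
$$C\langle\mathbf l\rangle\sum_{m\ge2}N^{-(m-1)/2}L^{m-2}(1+Lr)\lesssim\langle\mathbf l\rangle(N^{-1/2}+\kappa r).$$
Thus $r$ may be replaced by $N^{-1/2}+\kappa r$. After $\lceil4/\delta\rceil$ steps we reach $r\lesssim N^{-1/2}$. ∎

### 2.6 Quasimodes

Write $Z_n=z_{2\pi n/L}$. We identify $\mathcal F$ with the polynomials in the $Z_n$, sending the vacuum to $1$ and setting
$$a_n=\partial/\partial Z_n,\qquad Z_n=a_n^*+a_{-n}.$$
The Fock product becomes $\mathbb E_0[\bar FF']$, where $\bar Z_n=Z_{-n}$. The Gaussian expectation $\mathbb E_0$ is determined by $\mathbb E_01=1$ and $\mathbb E_0[Z_nF]=\mathbb E_0[a_{-n}F]$. Each $F\in\mathcal F_{n,p}$ is now also a function in $L^2(\mu)$, of momentum $2\pi p/L$.

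Define $H_0=\sum\varepsilon_{2\pi n/L}\,a_n^*a_n$ and
$$\Omega_K=\frac23\sum_{m,n,m+n\ne0}\sqrt{|mn(m+n)|}\,\Big[\operatorname{sgn}(mn)Z_{m+n}a_ma_n+1_{|m|,|n|\le K}\,\vartheta(m,n)Z_mZ_na_{m+n}\Big].$$

**Proposition 2.8.** *Fix $F\in\mathcal F_{n,p}$ and $F'\in\mathcal F$.*

(a) $\mathbb E[\bar FF']\to\langle F,F'\rangle_{\mathcal F}$.

(b) $\|(\mathcal L+W-2\pi cn/L)F\|=o(1/L)$.

(c) *For low states $f$ and each large fixed $K$, with $C$ independent of $K$,*
$$\big|\langle f,(\mathcal L+W-H_0-g\Omega_K)F\rangle\big|\le g\,\big(CK^{-1/2}+o(1)\big).$$

(d) *For $K\ge n$, the component of $\Omega_KF$ in $\mathcal F_{n,p}$ is $(C_++C_-)F$.*

*Proof.* For $k=O(1/L)$, (15) and Lemma 2.6 show that $\gamma_k\to0$ in every $L^{2j}(\mu)$. Hence (17) and (18) give $\mathbb E[Z_m\Phi]=\mathbb E[a_{-m}\Phi]+o(1)$ for each fixed polynomial $\Phi$. This proves (a), by induction on the degree.

On $G$ the chain rule gives
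$$\mathcal LF=H_0F+\sum_k\varepsilon_k\gamma_k\frac{\partial F}{\partial z_k}+\sum_{k+l\ne0}\operatorname{sgn}(kl)\sqrt{\varepsilon_k\varepsilon_l}\,\sigma_{k+l}z_{k+l}\frac{\partial^2F}{\partial z_k\partial z_l}.\tag{22}$$
Both sums have norm $o(1/L)$, the set $G^c$ contributes negligibly, and $\|WF\|\lesssim\rho^{-10}$. This proves (b).

For (c), note that $\sqrt{c/N}\,(2\pi/L)^{3/2}=\frac23g$. Keep the last sum in (22), and those quadratic terms of $\gamma_k$ with $|q_1|,|q_2|\le2\pi K/L$. By Lemmas 2.3 and 2.6, they equal $g\Omega_KF+o(g)$ in norm.

By (15), the remaining terms have coefficients
$$|\varepsilon_kB_m(\mathbf q)|\lesssim gN^{-(m-2)/2}\langle\mathbf q\rangle^{-R}.$$
For $m\ge3$, (21) bounds their total pairing with $f$ by $Cg\kappa^{m-2}$. For $m=2$ we may assume $|q_1|>2\pi K/L$. This momentum is unpaired once $K$ exceeds the indices occurring in $F$. So (19) and (20) give the bound $Cg(K^{-1/2}+\kappa)$.

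For (d), substitute $Z_m=a_m^*+a_{-m}$ and keep the terms that preserve $\sum|m|a_m^*a_m$. They are indexed by pairs $i,j$ of the same sign. In units of $\frac23\sqrt{|ij(i+j)|}$:

- The term $a_i^*a_j^*a_{i+j}$ has coefficient $\frac34$.
- The term $a_{i+j}^*a_ia_j$ has coefficient $1+2\vartheta(i+j,-j)=1-\frac i{2(i+j)}$. Its symmetrisation in $i,j$ is again $\frac34$.

The sum is $C_++C_-$. ∎

### 2.7 Counting

**Proposition 2.9.** *Fix $p$ and $\ell\in\{\frac14,\frac34,\frac54,\dots\}$. In the limit (1), the number of eigenvalues of $H-E_0$ with momentum $2\pi p/L$ that are at most $2\pi c\ell/L$ is eventually $\sum_{n<\ell}\dim\mathcal F_{n,p}$.*

*Proof.* Parts (a) and (b) of Proposition 2.8 give at least this many eigenvalues. We prove the upper bound by induction on $\ell$, for all $p$ together.

*The case $\ell=\frac14$.* Let $\lambda(N,L)$ be the lowest eigenvalue of $H-E_0$ with momentum $2\pi p/L$, the ground state excluded. It is continuous in $L$, as one sees by rescaling to the unit circle.

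For fixed $L'\ge1$ and $N\to\infty$, each excitation energy in a given momentum sector converges to its Bogoliubov value [DN, Theorem 1.1]. Therefore
$$\lim_{N\to\infty}L'\lambda(N,L')\ge L'\min_{k\in\frac{2\pi}{L'}\mathbb Z\setminus\{0\}}e_k,$$
and the right side exceeds $\pi c$ for large $L'$. We can thus choose $L'\le L$, tending to infinity slowly, with $L'\lambda(N,L')>\pi c/2$.

Suppose that $L\lambda(N,L)\le\pi c/2$ along a subsequence. Then there is $L''\in[L',L]$ with $L''\lambda(N,L'')=\pi c/2$, and the sequence $(N,L'')$ still satisfies (1). The corresponding eigenfunctions are low states of level $\pi c/2$, with $L''\|X\|^2\to\pi c/2$. The right side of (11) is then negative, which is impossible.

*From $\ell$ to $\ell+\frac12$.* Call a bounded sequence $h$ of symmetric functions *invisible* if it has momentum $2\pi p'/L$, with $p'$ fixed, and $\langle h,F\rangle\to0$ for each fixed $F\in\mathcal F$. By the induction hypothesis, the spectral subspace below $2\pi c\ell/L$ at that momentum is spanned, up to $o(1)$, by fixed polynomials. So an invisible sequence satisfies
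$$\langle h,(\mathcal L+W)h\rangle\ge\frac{2\pi c\ell}L\|h\|^2-o(L^{-1}).\tag{23}$$

Suppose the count fails at $\ell+\frac12$ along a subsequence. Let $D$ be the dimension of $\bigoplus_{n<\ell+1/2}\mathcal F_{n,p}$. In the span of $D+1$ eigenfunctions we find a low state $f$ of level $2\pi c(\ell+\frac12)$ orthogonal to that space. By Proposition 2.8(b) it is invisible. So (23) gives $\|X\|^2\gtrsim1/L$.

For $k=2\pi m/L$ with $m\neq0$ fixed, put
$$h_k=\varepsilon_k^{-1}\nabla f\cdot\nabla z_k=i\operatorname{sgn}(k)\,\varepsilon_k^{-1/2}\hat X_k.$$
This sequence is symmetric and bounded, and has momentum $2\pi(p+m)/L$. Taking $\Phi=fF$ in (18) gives $\mathbb E[h_kF]=\mathbb E[f\,a_m^*F]+o(1)\to0$. So $h_k$ is invisible too. Lemma 2.4 gives $\langle h_k,Wh_k\rangle=o(1/L)$, and (23) becomes
$$\|\nabla\hat X_k\|^2\ge\frac{2\pi c\ell}L\|\hat X_k\|^2-o(L^{-2}).$$

On the other hand,
$$\nabla_i\hat X_k=N^{-1/2}\sum_je^{ikx_j}\nabla_iX_j+ikN^{-1/2}e^{ikx_i}X_i,$$
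and the last term has norm $o(1/L)$. Fix $K$. The vectors $(N^{-1/2}e^{ikx_j})_j$ with $0<|k|\le K/L$ have Gram matrix $(\nu_{k-l})$. It equals $I+o(1)$ on $G$ and is bounded elsewhere. By Lemma 2.4 and (14),
$$\sum_{0<|k|\le K/L}\|\nabla\hat X_k\|^2\le\|\nabla X\|^2+o(L^{-2}).$$
Since $K$ is arbitrary, (10) now yields
$$\|\nabla X\|^2\ge\frac{2\pi c\ell}L\|X\|^2-o(L^{-2}).$$
But (11) is the opposite inequality with $\ell-\frac12$ in place of $\ell$. As $\|X\|^2\gtrsim1/L$, this is a contradiction. ∎

### 2.8 Conclusion

Let $\Pi$ be the orthogonal projection onto $\mathcal H_{n,p}$, and let $J$ be its restriction to $\mathcal F_{n,p}$. By Propositions 2.8 and 2.9, $J$ is eventually a bijection, with $JF=F+o(1)$ and $J^*J=I+o(1)$. Moreover $\Pi F'\to0$ for $F'\in\mathcal F_{n',p}$ with $n'\ne n$.

Every unit vector of $\mathcal H_{n,p}$ is now a low state. Apply Proposition 2.8(c) and (d), and let $K\to\infty$ after the limit (1). With the value of $\varepsilon_k$ from Lemma 2.3, we obtain
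$$(H-E_0)J=JH_{\rm eff}+o(g).$$
Multiplying by $J^*$ and subtracting the adjoint identity gives $[J^*J,H_{\rm eff}]=o(g)$. Expanding in powers of $J^*J-I$ then gives $[(J^*J)^{-1/2},H_{\rm eff}]=o(g)$. Hence the unitary map $U=J(J^*J)^{-1/2}$ satisfies
$$U^*(H-E_0)U=H_{\rm eff}+o(g)\quad\text{on }\mathcal F_{n,p}.$$

Theorem 1.1 follows from the min-max principle. Corollary 1.2 follows by expanding $e_k$, because $L^{-5}=o(g)$ when $\sqrt\rho/L$ is bounded.

Duhamel's formula gives the first part of Theorem 1.3. For the second, Lemma 2.6 bounds $\|Z_mUF'\|$ and $\|Z_{-m}F\|$. Since $UF-F\to0$ and $UF'-F'\to0$,
$$\langle UF,Z_mUF'\rangle=\langle F,Z_mF'\rangle+o(1)\to\langle F,(a_m^*+a_{-m})F'\rangle_{\mathcal F}.$$
It remains to note that $N\sigma_{2\pi m/L}\sim\sqrt{2\pi\rho|m|/c}$. ∎

## References

[BKP] D. Bambusi, T. Kappeler, T. Paul, *De Toda à KdV*, C. R. Math. Acad. Sci. Paris 347 (2009).

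[BZ] N. N. Bogoliubov, D. N. Zubarev, Zh. Eksp. Teor. Fiz. 28 (1955), 129.

[BPS] L. Boßmann, S. Petrat, R. Seiringer, *Asymptotic expansion of low-energy excitations for weakly interacting bosons*, Forum Math. Sigma 9 (2021).

[BR] A. Buryak, P. Rossi, *Double ramification cycles and quantum integrable systems*, Lett. Math. Phys. 106 (2016).

[DN] J. Dereziński, M. Napiórkowski, *Excitation spectrum of interacting bosons in the mean-field infinite-volume limit*, Ann. Henri Poincaré 15 (2014); arXiv:1305.3641.

[D] B. Dubrovin, *Symplectic field theory of a disk, quantum integrable systems, and Schur polynomials*, Ann. Henri Poincaré 17 (2016).

[F] E. Feenberg, *Theory of Quantum Fluids*, Academic Press, 1969.

[HS] B. Helffer, J. Sjöstrand, *On the correlation for Kac-like models in the convex case*, J. Stat. Phys. 74 (1994).

[ISG] A. Imambekov, T. L. Schmidt, L. I. Glazman, *One-dimensional quantum liquids: beyond the Luttinger liquid paradigm*, Rev. Mod. Phys. 84 (2012).

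[LNSS] M. Lewin, P. T. Nam, S. Serfaty, J. P. Solovej, *Bogoliubov spectrum of interacting Bose gases*, Comm. Pure Appl. Math. 68 (2015).

[M] P. Massart, *About the constants in Talagrand's concentration inequalities for empirical processes*, Ann. Probab. 28 (2000).

[PM1] M. Pustilnik, K. A. Matveev, *Low-energy excitations of a one-dimensional Bose gas with weak contact repulsion*, Phys. Rev. B 89 (2014); arXiv:1402.0231.

[PM2] M. Pustilnik, K. A. Matveev, *Fate of classical solitons in one-dimensional quantum systems*, arXiv:1507.05639.

[RM] Z. Ristivojevic, K. A. Matveev, *Decay of Bogoliubov excitations in one-dimensional Bose gases*, Phys. Rev. B 94 (2016); arXiv:1604.07373.

[R] A. V. Rozhkov, *Fermionic quasiparticle representation of Tomonaga–Luttinger Hamiltonian*, Eur. Phys. J. B 47 (2005).

[S] R. Seiringer, *The excitation spectrum for weakly interacting bosons*, Comm. Math. Phys. 306 (2011).

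[T] M. Talagrand, *New concentration inequalities in product spaces*, Invent. Math. 126 (1996).
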